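# Refuting semirandom k-XOR with no logarithmic loss

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that, for any 1 ≤ ℓ ≤ n, runs in time (en/ℓ)^{O(ℓ+k)} times a polynomial in the input length and certifies that a k-XOR instance with O(ε⁻² n (n/ℓ)^{k/2−1}) constraints has value at most 1/2 + ε. The hypergraph is arbitrary and only the right-hand sides are random. The constants are absolute, and there is no restriction on k ≥ 2 or on ε. A log-free trade-off was previously known only for random hypergraphs, in a restricted range of parameters. The proof replaces the trace method by a concave potential on moment matrices, which acts as a robust Hilbert series.

## 1. Introduction

A k-XOR instance consists of sets C₁,…,C_m ⊆ [n] of size at most k, with repetitions allowed, and signs b_j ∈ {±1}. Write x^C = ∏_{i∈C} x_i. An assignment x ∈ {±1}ⁿ satisfies a fraction 1/2 + (1/2m) Σ_j b_j x^{C_j} of the constraints x^{C_j} = b_j. *Strong refutation* asks for a certificate that this fraction is at most 1/2 + ε for every x.

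In the *random* model both the sets and the signs are random. In the *semirandom* model [Fei07, AGK21] the sets are arbitrary, and the signs are then drawn independently and uniformly. Put

$$V = n\,(n/\ell)^{k/2-1} = \ell\,(n/\ell)^{k/2}.$$

### Previous results

For fixed k, the following numbers of constraints suffice, up to constants, for strong refutation in time n^{O(ℓ)}.

| Source | Model | Constraints | Restrictions |
|---|---|---|---|
| Raghavendra–Rao–Schramm [RRS17] | random | V polylog n | shown for fixed ε |
| Ahn [Ahn20] | random | ε⁻² V log² n | k even |
| Wein–El Alaoui–Moore [WEM19] | random | ε⁻² V log n | k even |
| d'Orsi–Trevisan [dT23] | random | ε⁻² n^{k/2} | ℓ = O(1) |
| Schmidhuber–Hastings [SH26] | random | C_{k,δ} ε⁻² V | ℓ log n ≤ n^{1−δ}; for odd k also ℓ/n ≤ c_{k,δ} ε¹² |
| Guruswami–Kothari–Manohar [GKM22] | semirandom | V poly(log n, 1/ε) | |
| Hsieh–Kothari–Mohanty [HKM23] | semirandom | ε⁻² V log n (k even), ε⁻⁴ V log n (k odd) | 2k ≤ ℓ ≤ n/8 |

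Chan, d'Orsi and Xu [CdX26] obtain the even-arity dependence on ε for odd arity on random hypergraphs, keeping a logarithmic loss. To my knowledge, the best general trade-offs are [SH26] for random instances and [HKM23] for semirandom ones.

### Results

**Theorem 1.** There are an absolute constant K and a deterministic algorithm with the following properties. The input consists of integers k ≥ 2 and 1 ≤ ℓ ≤ n, sets C₁,…,C_m ⊆ [n] of size at most k, rational weights a_j ≥ 0, and signs b_j. Let f(x) = Σ_j a_j b_j x^{C_j}. In time (en/ℓ)^{O(ℓ+k)} · poly(input length), the algorithm outputs a number Cert such that:

1. On every input, Cert ≥ max_{x∈{±1}ⁿ} |f(x)|.
2. For any fixed sets and weights and uniformly random signs, Cert ≤ K‖a‖₂ √V with probability at least 1 − e⁻ⁿ.

Taking all a_j = 1 gives the following.

**Corollary 2.** For a semirandom k-XOR instance with m ≥ K² ε⁻² V constraints, with probability at least 1 − e⁻ⁿ the algorithm certifies that every assignment satisfies a fraction 1/2 ± ε of the constraints.

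**Corollary 3.** Fix arbitrary predicates P_j : {±1}^k → {0,1} and arbitrary scopes, for j ≤ m, and negate each literal independently with probability 1/2. Suppose m ≥ 2^k K² ε⁻² V. Then with probability at least 1 − 2^k e⁻ⁿ one can certify, in the same time, that every assignment satisfies a fraction m⁻¹ Σ_j E P_j ± ε of the constraints.

The improvements are as follows.

* **Semirandom instances.** We remove the factor log n from [HKM23], and for odd k we improve ε⁻⁴ to ε⁻². In particular, O(n^{k/2}) constraints suffice in polynomial time for every fixed k. This answers a question of Abascal, Guruswami and Kothari [AGK21].
* **Random instances.** We remove both restrictions in [SH26]. The log-free bound now holds for ℓ = n^{1−o(1)} and ℓ = Θ(n), and for all ε at odd arity. The constant is absolute, so k may grow with n.
* **Ahn's theorem.** In the model of [Ahn20] each k-tuple is sampled with probability p. Conditioning on the tuples and taking ℓ = d gives advantage O((d^{k/2−1} n^{k/2} p)^{−1/2}) with high probability. This is the bound of [Ahn20] without its factor log n, without its dependence on k, and for both parities of k.

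The algorithm solves sum-of-squares programs of degree at most 16ℓ + 4k. It uses two programs for even k, and a case analysis over (en/ℓ)^{O(ℓ)} programs for odd k. Unlike [SH26], we do not obtain a spectral algorithm or, for odd k, a single sum-of-squares proof. We prove no lower bounds. For fixed k and ε, the sum-of-squares lower bound of [KMOW17] matches V up to polylogarithmic factors.

### The idea

This paragraph is motivation only. Let k = 2r, and let h_t be the dimension of the polynomials of degree at most t modulo the constraints seen so far. A new constraint x^S = ±x^{S′} with |S| = |S′| = r identifies two subspaces of dimension h_{t−r}. It should therefore multiply the Hilbert series Σ_t z^t h_t by about 1 − z^r. At z = ℓ/n this series lies between 1 and O(e^ℓ), so there is room for only O(ℓz^{−r}) = O(V) constraints. No factor log n appears.

To handle approximately satisfied constraints, we replace h_t by the trace of the square root of a moment matrix.

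Several ingredients have precedents. Revealing bits against a concave potential is the pattern of Nayak's bound [Nay99]. Choosing a time when the potential moves slowly is as in [BRS11]. The trace of the square root is the regularizer of [ALO15]. A different dimension count removes the logarithm from the hypergraph Moore bound [BKNPW26]. The odd case starts from the standard Cauchy–Schwarz step (see [AOW15]), and we amplify probabilities with Marton's coupling [Mar86].

## 2. Pseudo-solutions

All probability spaces are finite, and ≲ and O(·) hide absolute constants. In Sections 2–6 we assume ℓ ≤ n/4 and set

$$z=\ell/n,\qquad r=\lfloor k/2\rfloor,\qquad T=8\ell+2r,\qquad d=T+2r,\qquad \eta=2^{-18\ell}.$$

Let 𝒫_t be the space of real functions on {±1}ⁿ of degree at most t, and let N_t be its dimension. Let ψ_t = (x^S)_{|S|≤t}, a column vector. For 0 < w < 1 we have Σ_{t≥0} w^t N_t = (1+w)ⁿ/(1−w). Using this with w = z and w = 2z gives the first two bounds below. The third follows from z^t N_t ≤ (1+z)ⁿ.

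$$\sum_{t\ge0}z^tN_t\le \tfrac43e^{\ell},\qquad \sum_{t>8\ell}z^tN_t\le 2^{-8\ell}e^{2\ell}<0.029,\qquad N_t\le z^{-t}e^{\ell}.\tag{1}$$

A *functional* is a linear map Γ from functions on the cube to ℝ. Its moment matrices are M_t(Γ) = Γ(ψ_t ψ_tᵀ). For a function g, the functional gΓ is q ↦ Γ(gq). Let U be the uniform expectation, so M_t(U) = I.

Call L *positive* if M_d(L) ⪰ 0. Then q ↦ L(q²)^{1/2} is a seminorm on 𝒫_d. Let |g|₁ be the sum of the absolute values of the coefficients of g. For positive L, g ∈ 𝒫_{2r} and q ∈ 𝒫_T, the triangle and Cauchy–Schwarz inequalities give

$$L(g^2q^2)\le |g|_1^2\,L(q^2),\qquad |L(gq^2)|\le |g|_1\,L(q^2).\tag{2}$$

A *system* is a finite list of inequalities g ≥ 0 with g ∈ 𝒫_{4r}. A *pseudo-solution* is a positive L with L(1) = 1 and M_T(gL) ⪰ −ηI for every g in the list.

**Lemma 4.** There is a deterministic test for rational systems that runs in time (en/ℓ)^{O(ℓ+k)} · poly(input length). It never rejects a system that has a solution in {±1}ⁿ, and it rejects every system that has no pseudo-solution.

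*Proof.* Use the coordinates L(x^S), 1 ≤ |S| ≤ 2d. The positive functionals with L(1) = 1 form a convex body. It lies in the ℓ_∞-ball of radius 1 and, by diagonal dominance, contains the ℓ_∞-ball of radius 1/N_d.

The ellipsoid method [GLS88] computes the maximum of the concave function min_g λ_min(M_T(gL)) over this body to within η/3. It takes time polynomial in N_{2d}, log(1/η) and the input length. Reject if the computed value is below −η/2. A true solution makes the maximum at least 0, and the absence of a pseudo-solution makes it less than −η. ∎

## 3. The potential

Call Λ *definite* if M_T(Λ) ≻ 0. For definite Λ and t ≤ T, put

$$D_t(\Lambda)=\log\det M_t(\Lambda),\qquad \|\Gamma\|_{\Lambda,t}=\big\|M_t(\Lambda)^{-1/2}M_t(\Gamma)M_t(\Lambda)^{-1/2}\big\|_F .$$

Equivalently, ‖Γ‖²_{Λ,t} = Σ_{α,β} Γ(q_α q_β)² for any basis (q_α) of 𝒫_t that is orthonormal for the inner product Λ(qq′). Define

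$$\Phi(\Lambda)=\sum_{t=0}^{T}z^t\operatorname{tr}M_t(\Lambda)^{1/2},\qquad \chi_\Lambda=\sum_{t=0}^{8\ell}z^t\,\psi_t^{\mathsf T}M_t(\Lambda)^{-1/2}\psi_t .$$

Let χ⁺_Λ be the second sum extended to all t ≤ T. Then χ_Λ is a sum of squares of elements of 𝒫_{8ℓ}, the difference χ⁺_Λ − χ_Λ is a sum of squares of elements of 𝒫_T, and Λ(χ⁺_Λ) = Φ(Λ).

Let dν(λ) = dλ/(2π√λ) on (0,∞). For s > 0,

$$\int\log\Big(1+\frac s\lambda\Big)d\nu=\sqrt s,\qquad \int\frac{d\nu}{s+\lambda}=\frac1{2\sqrt s},\qquad \int\frac{d\nu}{(s+\lambda)^2}=\frac1{4s^{3/2}}.\tag{3}$$

Hence

$$\Phi(\Lambda)-\Phi(\Lambda')=\sum_{t\le T}z^t\int\big[D_t(\Lambda+\lambda U)-D_t(\Lambda'+\lambda U)\big]\,d\nu.\tag{4}$$

Each D_t is concave, so Φ is concave.

**Lemma 5.** Let Λ be definite and let Γ be any functional.

(a) If |C| ≤ 2r and t + r ≤ T, then ‖x^C Γ‖_{Λ,t} ≤ ‖Γ‖_{Λ,t+r}.

(b) If Λ ± Γ are definite, then

$$\|\Gamma\|_{\Lambda,t}^2\le 2D_t(\Lambda)-D_t(\Lambda+\Gamma)-D_t(\Lambda-\Gamma).$$

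If moreover ±M_t(Γ) ⪯ ½M_t(Λ), the right side is at most 2‖Γ‖²_{Λ,t}.

(c) We have

$$\Gamma(\chi_\Lambda)^2\le 4\,\Phi(\Lambda)\sum_{t\le8\ell}z^t\int\|\Gamma\|^2_{\Lambda+\lambda U,\,t}\,d\nu .$$

*Proof.* (a) Write x^C = x^S x^{S′} with |S|, |S′| ≤ r. Let (q_α) be a Λ-orthonormal basis of 𝒫_t. Monomials square to 1, so (x^S q_α) and (x^{S′} q_α) are both Λ-orthonormal families in 𝒫_{t+r}. Thus the matrix Γ(x^S q_α · x^{S′} q_β) is a compression of the bilinear form Γ on 𝒫_{t+r}, and its Frobenius norm is at most ‖Γ‖_{Λ,t+r}.

(b) Let X = M_t(Λ)^{−1/2} M_t(Γ) M_t(Λ)^{−1/2}. The right side equals −log det(I − X²). Now use v ≤ −log(1−v) on [0,1), and −log(1−v) ≤ 2v on [0,1/4].

(c) Diagonalize M_t(Λ) orthogonally, with eigenvalues s_{tα}. Let g_{tα} be the diagonal entries of M_t(Γ) in the same basis. By Cauchy–Schwarz,

$$\Gamma(\chi_\Lambda)^2=\Big(\sum_{t\le 8\ell,\,\alpha}z^tg_{t\alpha}s_{t\alpha}^{-1/2}\Big)^2\le\Phi(\Lambda)\sum_{t\le 8\ell,\,\alpha}z^tg_{t\alpha}^2s_{t\alpha}^{-3/2}.$$

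Also ‖Γ‖²_{Λ+λU,t} ≥ Σ_α g²_{tα}/(s_{tα}+λ)². Integrate this using (3). ∎

## 4. Revealing the randomness

Let R_p be a random subset of a finite index set that contains each element independently with probability p. For a nonincreasing set function φ, differentiation gives

$$\mathbb E\sum_{i\notin R_p}\big[\varphi(R_p)-\varphi(R_p\cup\{i\})\big]=-(1-p)\frac{d}{dp}\mathbb E\varphi(R_p)\le-\frac{d}{dp}\mathbb E\varphi(R_p).\tag{5}$$

Let (ω_i) be a finite family of independent random variables. On the same probability space, let L be a random positive functional. Assume that always L = 0 or L(1) = 1, and that the latter has probability at least 1/2. The functional L may also depend on randomness other than ω.

Put Λ = L + ηU and Λ_R = E[Λ | (ω_i)_{i∈R}]. Write Φ_R, χ_R and χ⁺_R for the objects attached to Λ_R, and set

$$\gamma_i(R)=\Phi_R-\mathbb E[\Phi_{R\cup\{i\}}\mid\omega_R]\ \ge 0 .$$

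Finally let u = 8ℓ + log N_{8ℓ}. By (1), u ≲ ℓ log(1/z), and so

$$zu\lesssim\ell,\qquad u\lesssim\sqrt{n\ell}.\tag{6}$$

**Lemma 6.** There is p ∈ (0,1/2) with the following properties. Draw R = R_p independently of the given probability space, and let A = EΦ_R. Then A ≥ 1/2, E L(χ_R) ≤ E L(χ⁺_R) ≤ A, and:

(a) E Σ_{i∉R} γ_i(R) ≤ 6ℓA.

(b) Let c > 0, and let F be a random polynomial with M_T((F/c − 1)L) ⪰ −ηI always. Then E L(Fχ_R) ≥ 0.9cA.

(c) Let g_i be random polynomials on the given space. Put F = Σ_i g_i and

$$B_i=M_{8\ell}(\Lambda)^{-1/2}M_{8\ell}(g_iL)\,M_{8\ell}(\Lambda)^{-1/2}.$$

If Σ_i B_i² ⪯ zI always, then

$$\mathbb E\sum_{i\notin R}L(g_i\chi_R)\ge(1-p)\,\mathbb E L(F\chi_R)-3\sqrt{zu}\,A .$$

If 0 ⪯ B_i ⪯ I for all i always, then

$$\mathbb E\sum_{i\notin R}L(g_i\chi_R)\ge\tfrac38\,\mathbb E L(F\chi_R)-2uA .$$

*Proof.* For t ≤ T we have M_t(Λ_R) ⪰ ηI, and the diagonal entries of this matrix equal Λ_R(1) ≤ 1 + η. So tr M_t(Λ_R)^{1/2} ≤ √(1+η) N_t, and (1) gives Φ_R ≤ 2e^ℓ. The term t = 0 gives Φ_R ≥ E[L(1) | ω_R], so EΦ_R ≥ 1/2 for every R.

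Thus log EΦ_{R_p} decreases by at most ℓ + log 4 ≤ 3ℓ as p goes from 0 to 1/2. At some p ∈ (0,1/2) its derivative is at least −6ℓ. Applying (5) to φ(R) = EΦ_R proves (a).

The polynomials χ_R and χ⁺_R are determined by (R, ω_R). Hence EΛ(χ⁺_R) = EΛ_R(χ⁺_R) = A, which gives the upper bounds in the statement. By (1), EΛ(χ_R) ≥ A − 0.03. Since M_t(Λ_R)^{−1/2} ⪯ η^{−1/2}I, (1) also gives the pointwise bounds

$$\eta\,U(\chi_R)\le\sqrt\eta\cdot\tfrac43e^\ell\le0.01,\qquad \Lambda(\chi_R)\le 2\eta^{-1/2}e^{\ell}\le e^{8\ell}.$$

For (b), the hypothesis implies

$$L(F\chi_R)\ge c\,[L(\chi_R)-\eta U(\chi_R)]=c\,[\Lambda(\chi_R)-2\eta U(\chi_R)].$$

The expectation of the right side is at least c(A − 0.05) ≥ 0.9cA.

For (c) we use the following consequence of Lieb's theorem [Tro12, §3]. For a fixed symmetric matrix H and independent random symmetric matrices X_i,

$$\mathbb E\operatorname{tr}\exp\Big(H+\sum_iX_i\Big)\le\operatorname{tr}\exp\Big(H+\sum_i\log\mathbb Ee^{X_i}\Big).$$

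Fix s > 0. Condition on everything except R, and take X_i = s(1_{i∈R} − p)B_i. Hoeffding's lemma, applied to each eigenvalue of B_i, gives log E e^{X_i} ⪯ s²B_i²/8. Therefore

$$\zeta=\lambda_{\max}\Big(\sum_iX_i-\frac{s^2}8\sum_iB_i^2\Big)$$

satisfies E e^ζ ≤ N_{8ℓ}. By the definition of ζ,

$$\sum_{i\notin R}B_i\succeq(1-p)\sum_iB_i-\frac s8\sum_iB_i^2-\frac\zeta s\,I.\tag{7}$$

Write χ_R = ψ_{8ℓ}ᵀ W₀ ψ_{8ℓ} with W₀ ⪰ 0, and let W = M_{8ℓ}(Λ)^{1/2} W₀ M_{8ℓ}(Λ)^{1/2}. Then tr(B_i W) = L(g_i χ_R) and tr W = Λ(χ_R). From ζ ≤ u + e^{ζ−u} we get

$$\mathbb E[\zeta\operatorname{tr}W]\le uA+e^{8\ell}N_{8\ell}e^{-u}=uA+1\le2uA .$$

Pair (7) with W and take expectations. In the first case choose s = √(u/z). In the second choose s = 1 and use B_i² ⪯ B_i. ∎

A *block* is a random polynomial Σ_{j∈J} a_j b_j x^{C_j} with independent uniform signs, |C_j| ≤ 2r, a_j ≥ 0 and Σ_j a_j² ≤ z^r.

**Lemma 7.** Let (f_i) be at most 2n blocks with disjoint index sets J_i, and let b be the uniform vector of all their signs. Let 𝒜 be a set of sign vectors of density at least e^{−4n}. There is a coupling of b with a random b′ ∈ 𝒜 for which the following holds. If y_i denotes f_i with b replaced by b′, then

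$$\Pr\Big[\sum_i|f_i-y_i|_1^2\le40\ell\Big]\ge\tfrac12 .$$

*Proof.* Let b′ be uniform on 𝒜, and let μ_j = E[b′_j | b′₁,…,b′_{j−1}]. The chain rule for relative entropy and Pinsker's inequality give Σ_j Eμ_j² ≤ 8n.

Generate the pairs (b_j, b′_j) in order. Given the past, let b_j be uniform, let b′_j have mean μ_j, and let them differ with probability |μ_j|/2. Then |b_j − b′_j| has conditional mean |μ_j| and conditional variance at most 1.

So Σ_{j∈J_i} a_j|b_j − b′_j|, which bounds |f_i − y_i|₁, equals Σ_{j∈J_i} a_j|μ_j| plus a martingale sum of second moment at most z^r. By Cauchy–Schwarz,

$$\mathbb E\sum_i|f_i-y_i|_1^2\le2z^r\cdot8n+2z^r\cdot2n\le20\ell .$$

Markov's inequality finishes the proof. ∎

## 5. Even arity

**Proposition 8.** There is an absolute constant K₁ ≥ 1 such that the following holds. Let f = Σ_j a_j b_j x^{C_j}, with |C_j| ≤ 2r and uniform signs. Let c > 0 satisfy c ≥ K₁‖a‖₂ √(ℓz^{−r}). Then the system {f/c − 1 ≥ 0} has a pseudo-solution with probability less than e^{−4n}.

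*Proof.* Rescale f and c so that c = K₁√ℓ. Then f is a block. Suppose the set 𝒜 of signs admitting a pseudo-solution has density at least e^{−4n}. Apply Lemma 7 to obtain b′ and y. If |f − y|₁² ≤ 40ℓ, let L be a pseudo-solution of {y/c − 1 ≥ 0}. Otherwise let L = 0.

Apply Lemma 6 with ω_j = b_j and g_j = a_j b_j x^{C_j}. By part (b) and (2),

$$\mathbb EL(f\chi_R)\ge(0.9c-7\sqrt\ell)A.$$

By (2) we also have ‖B_j‖ ≤ a_j, so Σ_j B_j² ⪯ zI. Part (c) and (6) give

$$\mathbb E\sum_{j\notin R}L(g_j\chi_R)\ge\big(0.45c-O(\sqrt\ell)\big)A.\tag{8}$$

Now fix R, b_R and j ∉ R, and put Γ = E[b_j L | b_R]. Then Λ_{R∪{j}} = Λ_R + b_jΓ, and

$$\mathbb E[L(g_j\chi_R)\mid b_R]=a_j\,(x^{C_j}\Gamma)(\chi_R).$$

By Lemma 5(c) and 5(a), and then by Lemma 5(b) and (4),

$$(x^{C_j}\Gamma)(\chi_R)^2\le4\Phi_R\sum_{t\le8\ell}z^t\int\|\Gamma\|^2_{\Lambda_R+\lambda U,\,t+r}\,d\nu\le8z^{-r}\,\Phi_R\,\gamma_j(R).$$

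By Cauchy–Schwarz and Lemma 6(a), the left side of (8) is therefore at most

$$\Big(8z^{-r}A\sum_ja_j^2\Big)^{1/2}(6\ell A)^{1/2}\le7\sqrt\ell\,A .$$

Hence c ≲ √ℓ, a contradiction when K₁ is large enough. ∎

## 6. Sums of squares of blocks

For odd arity we reveal a whole block at once. The next lemma bounds the square of the block in terms of the resulting drop in potential.

**Lemma 9.** Let f = Σ_{j∈J} a_j b_j x^{C_j} be a block. Let a positive functional L and a polynomial y ∈ 𝒫_{2r} be random, with any joint distribution with b. Suppose that always

$$L(y^2q^2)\le(L+\eta U)(q^2)\qquad\text{for all }q\in\mathcal P_T.\tag{9}$$

Let Φ, χ and χ⁺ be attached to the functional EL + ηU, and let

$$\gamma=\Phi(\mathbb EL+\eta U)-\mathbb E\,\Phi\big(\mathbb E[L\mid b]+\eta U\big).$$

Then

$$\big(\mathbb EL(y^2\chi)\big)^2\lesssim\Phi\cdot\Big(\gamma+\mathbb EL\big((f-y)^2\chi^+\big)+z^r\Phi\Big).$$

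*Proof.* Fix λ > 0. Within this proof put Λ = L + (η+λ)U. For a random functional Γ and Q ⊆ J, write

$$\Gamma_Q=\mathbb E[\Gamma\mid b_Q],\qquad \partial_j\Gamma_Q=\mathbb E[b_j\Gamma\mid b_Q]\quad(j\notin Q).$$

Thus Γ_{Q∪{j}} = Γ_Q + b_j ∂_jΓ_Q. Let Q_p be a p-random subset of J, independent of everything else. For t ≤ T and h ∈ {0,1}, define

$$\delta_t=D_t(\Lambda_\emptyset)-\mathbb ED_t(\Lambda_J),$$

$$\rho_t=\mathbb EL\Big(\big((f-y)^2+z^r\big)\,\psi_t^{\mathsf T}M_t(\Lambda_\emptyset)^{-1}\psi_t\Big),$$

$$\mathcal E^h_t(p)=\mathbb E\sum_{j\notin Q_p}\big\|\partial_j(y^hL)_{Q_p}\big\|^2_{\Lambda_{Q_p},\,t}.$$

**Step 1: one multiplication by y.** We claim that for h ∈ {0,1}, t ≤ T − r, p ≤ 1/2 and Q = Q_p,

$$\mathbb E\big\|(y^{h+1}L)_Q\big\|^2_{\Lambda_Q,t}+\big\|(y^{h+1}L)_\emptyset\big\|^2_{\Lambda_\emptyset,t}\ \lesssim\ z^r\mathcal E^h_{t+r}(p)+\delta_t+\rho_t.\tag{10}$$

Write all bilinear forms on 𝒫_t in a fixed Λ_∅-orthonormal basis (q_α). Let G and Z be the matrices of Λ_Q and (y^{h+1}L)_Q. Then EG = I. By (9) and Cauchy–Schwarz, |L(y^{h+1}q²)| ≤ Λ(q²) for q ∈ 𝒫_T. Hence −G ⪯ Z ⪯ G.

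Let Π be the spectral projection of G onto [1/2, 2], and let Π′ = I − Π. For positive s outside [1/2, 2] we have 1 + s ≤ 10(s − 1 − log s). By concavity of D_t,

$$\mathbb E\operatorname{tr}(G-I-\log G)=-\mathbb E\log\det G\le\delta_t.$$

Therefore

$$\mathbb E\operatorname{tr}\big(\Pi'(I+G)\big)\le10\,\delta_t.\tag{11}$$

Next we bound ΠZΠ. Let f′ = Σ_{j∉Q} a_j b_j x^{C_j} and w = (1−p)y − f′. Then (1−p)Z = Z′ + Z″, where Z′ and Z″ are the matrices of (f′y^hL)_Q and (wy^hL)_Q.

We have (f′y^hL)_Q = Σ_{j∉Q} a_j x^{C_j} ∂_j(y^hL)_Q. Lemma 5(a) and Cauchy–Schwarz therefore give

$$\mathbb E\|G^{-1/2}Z'G^{-1/2}\|_F^2\le z^r\mathcal E^h_{t+r}(p).$$

For Z″, Cauchy–Schwarz and (9) give, for fixed Q and all v, q ∈ 𝒫_t,

$$\mathbb E[L(y^hv\cdot wq)\mid b_Q]^2\le\Lambda_Q(v^2)\;\mathbb E[L(w^2q^2)\mid b_Q].$$

Take the supremum over v with Λ_Q(v²) = 1, and sum over q = q_α. This yields

$$\mathbb E\|G^{-1/2}Z''\|_F^2\le\mathbb EL\Big(w^2\sum_\alpha q_\alpha^2\Big).$$

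The polynomial Σ_α q_α² = ψ_tᵀ M_t(Λ_∅)⁻¹ ψ_t is deterministic, and Q is independent of (b, L, y). Averaging over Q alone gives the identity of functions

$$\mathbb E_Q\,w^2=(1-p)^2(f-y)^2+p(1-p)\sum_ja_j^2 .$$

Hence E‖G^{−1/2}Z″‖²_F ≤ ρ_t. Since ‖ΠG^{1/2}‖ ≤ √2 and 1 − p ≥ 1/2, we conclude that

$$\mathbb E\|\Pi Z\Pi\|_F^2\lesssim z^r\mathcal E^h_{t+r}(p)+\rho_t.\tag{12}$$

The matrix G^{−1/2}ZG^{−1/2} is a contraction, and Π commutes with G. So

$$\|G^{-1/2}ZG^{-1/2}\|_F^2\le4\|\Pi Z\Pi\|_F^2+2\operatorname{tr}\Pi'.$$

With (11) and (12), this bounds the first term of (10).

The second term is ‖Y‖²_F, where Y = EZ is a contraction. From −G ⪯ Z ⪯ G we get two facts: ‖ΠZΠ′‖²_F ≤ 2 tr(GΠ′), and Π′ZΠ′ has trace norm at most tr(GΠ′). The second fact and (11) give

$$\|Y\|_F^2=\mathbb E\operatorname{tr}(YZ)\le\|Y\|_F\big(\mathbb E\|Z-\Pi'Z\Pi'\|_F^2\big)^{1/2}+10\delta_t .$$

Using the first fact and (11) again,

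$$\|Y\|_F^2\le\mathbb E\|Z-\Pi'Z\Pi'\|_F^2+20\delta_t\le\mathbb E\|\Pi Z\Pi\|_F^2+60\delta_t.$$

Together with (12), this proves (10).

**Step 2: bounding 𝓔⁰ and 𝓔¹.** For any random definite functional Θ, Lemma 5(b) and (5) give

$$\int_0^p\mathbb E\sum_{j\notin Q_s}\|\partial_j\Theta_{Q_s}\|^2_{\Theta_{Q_s},t}\,ds\le2\big[D_t(\Theta_\emptyset)-\mathbb ED_t(\Theta_{Q_p})\big].\tag{13}$$

Since ∂_jΛ_Q = ∂_jL_Q, taking Θ = Λ shows that

$$\int_0^1\mathcal E^0_t(s)\,ds\le2\delta_t.\tag{14}$$

Now take Θ^± = Λ ± ½yL. Their moment matrices lie between ½M_t(Λ) and (3/2)M_t(Λ). So they are definite, and

$$\|\Gamma\|_{\Lambda_Q,t}\le\tfrac32\|\Gamma\|_{\Theta^\pm_Q,t}\qquad\text{for every }\Gamma.$$

Also yL = Θ⁺ − Θ⁻. Hence (13) gives

$$\int_0^p\mathcal E^1_t(s)\,ds\lesssim\sum_\pm\big[D_t(\Theta^\pm_\emptyset)-\mathbb ED_t(\Theta^\pm_{Q_p})\big].$$

By concavity, Σ_± D_t(Θ^±_∅) ≤ 2D_t(Λ_∅). By the second part of Lemma 5(b),

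$$\sum_\pm D_t(\Theta^\pm_Q)\ge2D_t(\Lambda_Q)-\tfrac12\|(yL)_Q\|^2_{\Lambda_Q,t}.$$

Therefore

$$\int_0^p\mathcal E^1_t(s)\,ds\lesssim\delta_t+\mathbb E\|(yL)_{Q_p}\|^2_{\Lambda_{Q_p},t}.$$

Bound the last term by (10) with h = 0, average over p ∈ [1/4, 1/2], and use (14). For t ≤ T − r this gives

$$\int_0^{1/4}\mathcal E^1_t(s)\,ds\lesssim z^r\delta_{t+r}+\delta_t+\rho_t.\tag{15}$$

**Step 3: summing over levels.** Apply (10) with h = 1, average over p ∈ [0, 1/4], and use (15) at level t + r. For t ≤ T − 2r = 8ℓ we obtain

$$\|\mathbb E[y^2L]\|^2_{\Lambda_\emptyset,t}\lesssim\delta_t+z^r\delta_{t+r}+z^{2r}\delta_{t+2r}+\rho_t+z^r\rho_{t+r}.$$

Multiplying by z^t and summing,

$$\sum_{t\le8\ell}z^t\,\|\mathbb E[y^2L]\|^2_{\Lambda_\emptyset,t}\lesssim\sum_{t\le T}z^t(\delta_t+\rho_t).$$

Integrate over λ against ν. By (4) and (3), the right side becomes

$$\gamma+\tfrac12\,\mathbb EL\big(((f-y)^2+z^r)\chi^+\big).$$

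Since E L(χ⁺) ≤ Φ, Lemma 5(c) with Γ = E[y²L] completes the proof. ∎

**Proposition 10.** There is an absolute constant K₂ ≥ 1 such that the following holds. Let (f_i) be at most 2n blocks with disjoint sets of independent signs, and let c ≥ K₂√(nℓ). Then the system

$$\{\,1-f_i^2\ge0\ \text{ for all }i\,\}\ \cup\ \Big\{\,c^{-1}\sum_if_i^2-1\ge0\,\Big\}$$

has a pseudo-solution with probability less than e^{−4n}.

*Proof.* Suppose not. Apply Lemma 7 to the set of signs admitting a pseudo-solution. If Σ_i |f_i − y_i|₁² ≤ 40ℓ, let L be a pseudo-solution of the system with y_i in place of f_i. Otherwise let L = 0. In both cases (9) holds for every y_i.

Apply Lemma 6, taking ω_i to be the signs of f_i and g_i = y_i². Positivity of L and (9) give 0 ⪯ B_i ⪯ I. By parts (b) and (c) of that lemma and (6),

$$\mathbb E\sum_{i\notin R}L(y_i^2\chi_R)\ge\big(c/3-O(\sqrt{n\ell})\big)A.\tag{16}$$

Condition on R and ω_R. For i ∉ R the signs of f_i are still uniform, so Lemma 9 applies to the conditional law. It gives

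$$\mathbb E[L(y_i^2\chi_R)\mid R,\omega_R]\lesssim\Phi_R^{1/2}\Big(\gamma_i(R)+\mathbb E\big[L((f_i-y_i)^2\chi_R^+)\mid R,\omega_R\big]+z^r\Phi_R\Big)^{1/2}.$$

By (2), Σ_i L((f_i − y_i)²χ⁺_R) ≤ 40ℓ L(χ⁺_R), and each summand is nonnegative. Sum over i ∉ R, take expectations, and use Cauchy–Schwarz and Lemma 6(a). The left side of (16) is then

$$\lesssim(2nA)^{1/2}\,(6\ell A+40\ell A+2nz^rA)^{1/2}\lesssim\sqrt{n\ell}\,A,$$

because nz^r ≤ ℓ. Hence c ≲ √(nℓ), a contradiction when K₂ is large enough. ∎

## 7. The algorithm

*Proof of Theorem 1.* Let σ = ‖a‖₂, and assume σ > 0. Irrational thresholds and outputs below are rounded up to rationals within a factor of 2, which affects only the constants.

**The case ℓ > n/4.** Compute max|f| by enumerating the 2ⁿ = 2^{O(ℓ)} assignments. By Hoeffding's inequality and a union bound, the maximum exceeds 3σ√n with probability at most 2^{n+1}e^{−9n/2} ≤ e⁻ⁿ. Since V ≥ n, this suffices.

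From now on ℓ ≤ n/4. We run the test of Lemma 4 on a family of systems. If any of them is not rejected, we output the trivial bound Σ_j a_j.

**Even k = 2r.** Here V = ℓz^{−r}. Let c = K₁σ√V, and test the two systems {f/c − 1 ≥ 0} and {−f/c − 1 ≥ 0}. If both are rejected, then max|f| < c and we output c. By Proposition 8 this happens with probability at least 1 − 2e^{−4n}.

**Odd k = 2r + 1.** First set aside the terms with a_j² > σ²/n. There are fewer than n of them, so their total weight is at most σ√n.

Give each remaining term a root v ∈ C_j, taking v = 1 if C_j is empty. Then x^{C_j} is x_v times a monomial of degree at most 2r. Split the terms with a given root greedily into groups, closing a group once its sum of squared weights reaches σ²/n. Every group has squared weight at most 2σ²/n. There are at most n closed groups and at most n others. Add empty groups so that there are exactly 2n.

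Let f_i be the sum of the terms in group i with the root variable factored out. The grouping does not depend on the signs, and

$$|f(x)|\le\sigma\sqrt n+\sum_{i=1}^{2n}|f_i(x)|.$$

Put

$$\theta=K_1\sigma\sqrt{2z^{-r}/n},\qquad c=K_2\sqrt{n\ell}.$$

For every H ⊆ [2n] with |H| = ℓ, test the following systems.

* (A) For each s ∈ {±1}^H, the single inequality (ℓθ)⁻¹ Σ_{i∈H} s_i f_i − 1 ≥ 0.
* (B) The inequalities 1 − (f_i/θ)² ≥ 0 for all i ∉ H, together with c⁻¹ Σ_{i∉H} (f_i/θ)² − 1 ≥ 0.

The number of systems is $\binom{2n}{\ell}(2^\ell+1)$. This is (en/ℓ)^{O(ℓ)}, which gives the running time, and it is also at most e^{3n}.

*Soundness.* Suppose all systems are rejected. Given x, let H index the ℓ largest values of |f_i(x)|. By (A), Σ_{i∈H} |f_i(x)| < ℓθ. Hence |f_i(x)| < θ for every i ∉ H. By (B) it follows that Σ_{i∉H} f_i(x)² < cθ². So we may output

$$\mathrm{Cert}=\sigma\sqrt n+\ell\theta+\theta\sqrt{2nc}\ \lesssim\ \sigma z^{-r/2}(n\ell)^{1/4}=\sigma\sqrt V .$$

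*Success probability.* The polynomial Σ_{i∈H} s_i f_i has monomials of degree at most 2r and squared weight at most 2ℓσ²/n. Also

$$\ell\theta\ge K_1\sqrt{2\ell\sigma^2/n}\,\sqrt{\ell z^{-r}}.$$

So Proposition 8 applies to each system (A). Each f_i/θ is a block, so Proposition 10 applies to each system (B). By a union bound, all systems are rejected with probability at least 1 − e^{3n}e^{−4n} = 1 − e⁻ⁿ. ∎

*Proof of Corollary 3.* Expand each predicate in its Fourier series. Fix a nonempty S ⊆ [k]. The products of the literal signs in positions S are independent and uniform across constraints. Theorem 1 therefore applies to the sum of the S-terms, with weights $|\widehat P_j(S)|$. With probability at least 1 − 2^k e⁻ⁿ, the certificates add up to at most

$$K\sqrt V\sum_{S\ne\emptyset}\Big(\sum_j\widehat P_j(S)^2\Big)^{1/2}\le K\sqrt{2^kmV}\le\varepsilon m,$$

by Cauchy–Schwarz and Parseval. ∎
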